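\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BI}{\mathrm{BMO}_{\mathcal I}}
\newcommand{\Hk}{\mathrm{Hank}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Riesz commutators and little product BMO]
{Riesz commutators and little product BMO:\\
a short proof without iteration, a counterexample with it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ou, Petermichl and Strouse stated a two-sided estimate between the little
product BMO norm of a function and the norms of its iterated commutators with
tensor products of Riesz transforms. We show by a short modulation argument
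that these commutator norms are equivalent to those formed with single Riesz
transforms. This proves their theorem when there is no iteration, and its
upper half in general.

The rest of the theorem cannot be proved, because it is false. The lower
estimate fails whenever the commutator is iterated, in all dimensions and for
all $1<p<\infty$. The counterexample is an analytic polynomial on the bidisk
with Hankel norm $O(N^{1/2})$ and $L^4$ norm at least $cN^{3/4}$. It also
disproves the Ferguson--Lacey theorem. A two-sided estimate is restored when
wavelet multipliers replace the Riesz transforms.
\end{abstract}

\maketitle

\section{Introduction}

In one parameter, BMO can be recognized through mean oscillation, through
duality with $H^1$, or through commutators. With several independent dilations
these descriptions come apart, and one must ask which space a given family of
commutators detects.

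The one-parameter answer is due to Nehari \cite{N} for the Hilbert transform
and to Coifman, Rochberg and Weiss \cite{CRW} for Riesz transforms. In two
parameters, Ferguson and Sadosky \cite{FS} showed that $[H_1H_2,b]$ detects
little BMO. Ferguson and Lacey \cite{FL} stated that $[H_1,[H_2,b]]$ detects
the product BMO of Chang and Fefferman. This statement was extended to more
parameters in \cite{LT} and to Riesz transforms in \cite{LPPW}.

Ou, Petermichl and Strouse \cite{OPS} combined the two kinds of commutator.
Divide the variables into $l$ blocks by a partition $\mathcal I$, and let $T_s$
run over tensor products of Riesz transforms in the $s$th block. Their main
theorem (Theorems 4 and 5 in the arXiv version) asserts that
\begin{equation}\label{claim}
 \|b\|_{\BI}\lesssim
 \max_{T_1,\dots,T_l}\|[T_1,\dots[T_l,b]\dots]\|_{p\to p}
 \lesssim\|b\|_{\BI}.
\end{equation}
Their lower estimate passes through cone multipliers, averages of zonal
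harmonics and a stability theorem for Journ\'e commutators. It takes the lower
bounds of \cite{FL,LPPW} as input. Volberg later found a gap in the proof of
\cite{FL}; see Holmes, Treil and Volberg \cite{HTV}, who refute a step of the
proof but not the statement. Whether the statement holds is posed as an open
problem in the recent papers \cite{BaP,LW}.

We give a short proof of the part of \eqref{claim} that is true, and we
disprove the remainder. First, conjugation by a rapidly oscillating exponential
turns any unwanted Riesz transform into a scalar and leaves $b$ unchanged. So
the commutators with tensor products dominate those with single Riesz
transforms, with constant $1$. This one step replaces the constructions of
\cite{OPS} just listed and reduces \eqref{claim} to the statement of
\cite{LPPW}. In particular it proves \eqref{claim} for $l=1$.

Second, \emph{the left inequality in \eqref{claim} is false for every
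$l\ge2$}, and so are the lower bounds of \cite{FL,LT,LPPW}. We know of no
earlier counterexample. Third, \eqref{claim} holds in $L^2$ for all $l$ and all
bounded symbols if one tests with wavelet multipliers instead. The upper
estimate for general Journ\'e operators in \cite[Section 5]{OPS} is unaffected,
and we do not reprove it.

Several ingredients have antecedents. Frequency translations occur in the
Toeplitz lemmas of \cite{OPS}, where they are applied to analytic projections
and cone operators. Other lower bounds for $l=1$ are in \cite{DLWY,LMV}. Our
tree of incomparable scales is modelled on Carleson's counterexample \cite{C}
(see also \cite{T}). The use of $L^4$ to rule out product BMO goes back to
R.~Fefferman's work on rectangular BMO \cite{F}. The new point is to build the
tree from Riesz products with frequencies in the second and fourth quadrants,
so that analytic functions behave like martingales along every branch. The
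transfer to Riesz transforms uses Stechkin's decomposition of multipliers of
bounded variation. The wavelet result adapts an argument of Blasco and Pott
\cite{BP} for Haar multipliers.

No lemma of \cite{OPS} is used. The commutator estimates that we quote are
listed in Section~\ref{background}, and the construction in
Section~\ref{hilbert} needs none of them.

\section{Multi-parameter background}\label{background}

Write $\R^{\vec d}=\R^{d_1}\times\dots\times\R^{d_t}$, with all $d_k\ge1$. The
Riesz transform $R_{k,j}$ acts in the variable $x_k$ and has symbol
$-i\xi_{k,j}/|\xi_k|$. For $d_k=1$ it is the Hilbert transform. We put
$R_{k,0}=\mathrm{Id}$.

\subsection{Product BMO}
The product Hardy space has the norm
\[
 \|h\|_{H^1}=\sum_{0\le j_k\le d_k}\|R_{1,j_1}\cdots R_{t,j_t}h\|_1 .
\]
Product BMO is its dual \cite{CF,GS}, and we give it the dual norm, which is
translation invariant. In each $\R^{d_k}$ fix a real orthonormal basis of
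sufficiently smooth, compactly supported wavelets \cite{Me}. A tensor product
$\psi$ of such wavelets is attached to a dyadic rectangle $Q_\psi$ and is
supported in a fixed dilate of it. The Chang--Fefferman theorem, in wavelet
form, gives for bounded $b$
\begin{equation}\label{carleson}
 \|b\|_{\BMO}^2\sim\sup_U\frac1{|U|}\sum_{Q_\psi\subset U}
 |\langle b,\psi\rangle|^2,
\end{equation}
where $U$ runs over open sets of finite measure.

\subsection{Little product BMO}
Let $\mathcal I=(I_1,\dots,I_l)$ be a partition of $\{1,\dots,t\}$. Given
$k_s\in I_s$ for each $s$, let $x'$ denote the variables other than
$x_{k_1},\dots,x_{k_l}$. Following \cite{OPS}, set
\[
 \|b\|_{\BI}=\max_{k_1,\dots,k_l}\ \esssup_{x'}\|b(\cdot,x')\|_{\BMO},
\]
with the $l$-parameter product BMO norm on the right. For $l=1$ this is little
BMO.

\subsection{Commutators}
Let $T_s$ act in the variables of $I_s$, and put $T_S=\prod_{s\in S}T_s$. The
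commutator $C(T_1,\dots,T_l;b)=[T_1,\dots[T_l,b]\dots]$ satisfies
\begin{equation}\label{form}
 \langle C(T_1,\dots,T_l;b)f,g\rangle
 =\sum_{S\subset\{1,\dots,l\}}(-1)^{|S|}\int b\,T_Sf\,\overline{T_{S^c}^*g}.
\end{equation}
If the $T_s$ are bounded Fourier multipliers and $f,g\in C_c^\infty$, then
$T_Sf\,\overline{T_{S^c}^*g}\in C_c^\infty$, because in each variable one of
the two factors keeps its compact support. Thus \eqref{form} defines the
commutator, and its possibly infinite norm, for all $b\in L^1_{\rm loc}$.

For $\vec n=(n_s)$ with $1\le n_s\le|I_s|$, let
\[
 \Gamma_{\vec n,p}(b)=\max\|C(T_1,\dots,T_l;b)\|_{p\to p},
\]
where $T_s$ runs over products of $n_s$ Riesz transforms in distinct variables
of $I_s$. We quote three results, with $1<p<\infty$.
\begin{itemize}
\item[(A)] On $\R^d$, $\max_j\|[R_j,b]\|_{p\to p}\sim\|b\|_{\BMO}$ for
$b\in L^1_{\rm loc}$ \cite{CRW}.
\item[(B)] If each block is a single variable and each $T_s$ is a Riesz
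transform, then $\|C(T_1,\dots,T_l;b)\|_{p\to p}\lesssim\|b\|_{\BMO}$
\cite{LPPW2}.
\item[(C)] For $p=2$, (B) holds for arbitrary Calder\'on--Zygmund operators
$T_s$, with a bound depending only on the dimensions and on their
Calder\'on--Zygmund constants \cite{DO}.
\end{itemize}
Results (B) and (C) are upper bounds and do not depend on \cite{FL}.

\begin{lemma}\label{slice}
If $T_s$ is a Riesz transform in the variable $x_{k_s}$ for each $s$, then
\[
 \|C(T_1,\dots,T_l;b)\|_{p\to p}
 =\esssup_{x'}\|C(T_1,\dots,T_l;b(\cdot,x'))\|_{p\to p}.
\]
For bounded $b$ and $p=2$, this holds for any bounded operators $T_s$ on
$L^2(\R^{d_{k_s}})$.
\end{lemma}

\begin{proof}
Fubini's theorem and H\"older's inequality give $\le$. Conversely, let $\Gamma$
be the left side and put
$\lambda(x')=\langle C(T_1,\dots,T_l;b(\cdot,x'))f,g\rangle$. Testing on
$f\otimes u$ and $g\otimes v$ gives
$|\int\lambda u\bar v|\le\Gamma\|f\|_p\|g\|_{p'}\|u\|_p\|v\|_{p'}$. Hence
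$|\lambda|\le\Gamma\|f\|_p\|g\|_{p'}$ almost everywhere. Now let $f$ and $g$
run through a countable dense set of test functions.
\end{proof}

\section{The case of Hilbert transforms}\label{hilbert}

We work on $\T^2$, with coordinates $(x,y)$ and normalized measure. A function
is \emph{analytic} if its spectrum lies in $\{0,1,2,\dots\}^2$. For analytic
$F\in L^2$, the norm of the little Hankel form is
\[
 \|F\|_{\Hk}=\sup\Big\{\Big|\int\overline F fg\Big|:\
 f,g\text{ analytic polynomials},\ \|f\|_2,\|g\|_2\le1\Big\}.
\]

\begin{theorem}\label{example}
For each $N\ge1$ there is a trigonometric polynomial $F$ with spectrum in
$\{1,2,\dots\}^2$ such that
\[
 \|F\|_{\Hk}\le300\,N^{1/2},\qquad \|F\|_4^4\ge N^3/24 .
\]
\end{theorem}

To relate this to commutators, let $P^x_a$ and $P^y_a$ be the projections onto
frequencies $\ge a$ in $x$ and in $y$. Multiplication by an analytic polynomial
$F$ preserves their ranges. Therefore
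$[P^x_a,[P^y_c,F]]=P^x_aP^y_cF(1-P^x_a)(1-P^y_c)$. Suppose that $u$ and $v$ are
polynomials in the ranges of $(1-P^x_a)(1-P^y_c)$ and $P^x_aP^y_c$,
respectively. Then $\bar uv$ is the product of the analytic polynomials
$e^{i(ax+cy)}\bar u$ and $e^{-i(ax+cy)}v$. It follows that
\begin{equation}\label{hankcomm}
 \|[P^x_a,[P^y_c,F]]\|_{2\to2}\le\|F\|_{\Hk}\qquad(a,c\in\Z).
\end{equation}

\begin{corollary}
The estimate $\|b\|_{\BMO(\T^2)}\lesssim\|[H_1,[H_2,b]]\|_{2\to2}$ is false.
So is the estimate
$\|b\|_{\BMO_{(13)(2)}(\T^3)}\lesssim\|[H_2,[H_3H_1,b]]\|_{2\to2}$ of
\cite[Theorem 3]{OPS}.
\end{corollary}

\begin{proof}
As in \cite{OPS}, take $H_1=2P_0^x-1$ and $H_2=2P^y_0-1$. Let $b=F(x_1,x_2)$.
By \eqref{hankcomm}, both commutators have norm $O(N^{1/2})$. By M.~Riesz's
theorem $L^{4/3}(\T^2)$ embeds in the product Hardy space, so
$\|F\|_{\BMO}\gtrsim\|F\|_4\gtrsim N^{3/4}$.
\end{proof}

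\subsection*{The construction}
Let $V$ be the binary tree of words of length at most $N$ in the letters $0,1$.
We write $o$ for the empty word, $|v|$ for the length of $v$, $v^-$ for its
parent and $v^{(k)}$ for its $k$th ancestor. The relation $u\preceq v$ means
that $u$ is a prefix of $v$, and $u\prec v$ that it is a proper prefix.

Number $V$ by $0,1,2,\dots$ in dictionary order, each word preceding its
extensions. Call the numbering $\sigma$ when the letter $0$ comes before $1$,
and $\tau$ when $1$ comes before $0$. These have two evident properties.
\begin{itemize}
\item[(T1)] In either numbering, $\{v:u\preceq v\}$ is an interval that begins
at $u$.
\item[(T2)] If $\sigma(u)<\sigma(v)$ and $\tau(u)<\tau(v)$, then $u\prec v$.
\end{itemize}

Choose a trigonometric polynomial $\phi$ on $\T$ with
\[
 0\le\phi\le1,\qquad\int\phi=\frac12,\qquad
 \int\phi^4\ge\frac12\Big(1-\frac1{2N}\Big).
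\]
A Fej\'er mean of high order of the indicator of a half circle will do. Let
$D\ge1$ be its degree, and define
\[
 \alpha_v=(10D)^{\sigma(v)},\quad \beta_v=(10D)^{\tau(v)},\quad
 \phi_v(x,y)=\phi(\alpha_vx-\beta_vy),\quad
 w_v=\prod_{o\prec u\preceq v}\phi_u .
\]
Thus $w_o=1$ and $0\le w_v\le1$. Write $\deg_x$ and $\deg_y$ for the largest
modulus of a frequency in $x$ and in $y$. Then
\[
 \deg_xw_v<2D\alpha_v,\quad\deg_yw_v<2D\beta_v,\qquad
 \alpha_v\ge10D\alpha_u,\quad\beta_v\ge10D\beta_u\quad(u\prec v).
\]
The polynomial of Theorem~\ref{example} will be
\begin{equation}\label{defF}
 F=\sum_{v\ne o}\varepsilon_vF_v,\qquad
 F_v=w_v\,e^{3iD(\alpha_vx+\beta_vy)},
\end{equation}
for suitable signs $\varepsilon_v=\pm1$.

Put $A_v=5D\alpha_v$ and $B_v=5D\beta_v$. Let $E_v$ be the Fourier projection
onto the box $\Lambda_v=[0,A_v)\times[0,B_v)$. These boxes increase along each
branch. Set $\Delta_v=E_v-E_{v^-}$ and $\Delta_o=E_o$.

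\begin{lemma}\label{integrate}
Let $u\preceq v$, and let $G$ be a trigonometric polynomial with $\deg_xG<A_u$
or $\deg_yG<B_u$. Then $\int w_vG=2^{|u|-|v|}\int w_uG$.
\end{lemma}

\begin{proof}
Suppose that $u\prec v$ and $\deg_xG<A_u$; the other case is symmetric. Then
$\deg_x(w_{v^-}G)<7D\alpha_{v^-}<\alpha_v$. So only the constant term of
$\phi_v$ contributes to $\int\phi_vw_{v^-}G$, which therefore equals
$\frac12\int w_{v^-}G$. Iterate.
\end{proof}

\begin{lemma}\label{square}
For every analytic polynomial $f$,
\[
 \sum_{v\in V}\int w_v|\Delta_vf|^2\le100\,\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $X_v=[A_{v^-},A_v)$ and $Y_v=[B_{v^-},B_v)$, with $X_o=[0,A_o)$ and
$Y_o=[0,B_o)$. The frequency set of $\Delta_v$ is the disjoint union of the
rectangles
\[
 X_v\times Y_{v^{(k)}}\quad(0\le k\le|v|),\qquad
 X_{v^{(k)}}\times Y_v\quad(1\le k\le|v|).
\]
If $g$ has spectrum in one of them, then Lemma~\ref{integrate} applies to
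$G=|g|^2$ and $u=v^{(k)}$. It gives
\begin{equation}\label{gain}
 \int w_v|g|^2=2^{-k}\int w_{v^{(k)}}|g|^2\le2^{-k}\|g\|_2^2 .
\end{equation}

We claim that for fixed $k$ each point lies in at most two of the rectangles
$X_v\times Y_{v^{(k)}}$. Suppose that the rectangles of $v\ne v'$ meet. Neither
vertex is $o$, since $X_o$ meets no other $X_u$. Call their parents $q$ and
$q'$, and assume $\sigma(q)\le\sigma(q')$. As $X_v$ meets $X_{v'}$, we have
$\sigma(q)\le\sigma(q')<\sigma(v)$. Hence $q\preceq q'$ by (T1).
\begin{itemize}
\item If $k=0$, then $Y_v$ meets $Y_{v'}$, so also $\tau(q')<\tau(v)$. By (T2),
$q'\prec v$, and therefore $q'=q$.
\item If $k\ge1$, then $v^{(k)}$ and $v'^{(k)}$ are both prefixes of $q'$. The
intervals $Y_u$ along one branch are disjoint, so $v^{(k)}=v'^{(k)}$. Thus
$|v|=|v'|$, and again $q'=q$.
\end{itemize}
So $v$ and $v'$ are siblings, which proves the claim. By symmetry it also holds
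for the rectangles $X_{v^{(k)}}\times Y_v$.

Now sum over $k$ by the triangle inequality in $\bigoplus_vL^2(w_v)$. By
\eqref{gain}, the claim and Parseval's identity,
\[
 \Big(\sum_v\int w_v|\Delta_vf|^2\Big)^{1/2}
 \le2\sum_{k\ge0}2^{-k/2}\sqrt2\,\|f\|_2\le10\,\|f\|_2 .\qedhere
\]
\end{proof}

The next lemma is where analyticity and the minus sign in the definition of
$\phi_v$ matter.

\begin{lemma}\label{embed}
For every analytic polynomial $f$ and every $0\le k\le N$,
\[
 \sum_{|v|=k}\int w_v|E_vf|^2\le200\,\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{orth}
 \int w_v\,\Delta_uf\,\overline{\Delta_rf}=0
 \qquad\text{if }r\prec u^-\text{ and }u\preceq v .
\end{equation}
By Lemma~\ref{integrate} we may assume $v=u$. The integrand is then
$(\phi_u\Delta_uf)\,G$, where $G=w_{u^-}\overline{\Delta_rf}$. We have
$\deg_xG<2D\alpha_{u^-}+5D\alpha_r<A_{u^-}$, and likewise $\deg_yG<B_{u^-}$.
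Every frequency of $\phi_u\Delta_uf$ has the form
\[
 (\xi+m\alpha_u,\ \eta-m\beta_u),\qquad
 m\in\Z,\quad\xi,\eta\ge0,\quad(\xi,\eta)\notin\Lambda_{u^-}.
\]
If $m>0$, its first coordinate is at least $\alpha_u\ge A_{u^-}$. If $m<0$, its
second coordinate is at least $\beta_u\ge B_{u^-}$. If $m=0$, then
$\xi\ge A_{u^-}$ or $\eta\ge B_{u^-}$. In no case can it cancel a frequency of
$G$. This proves \eqref{orth}.

In the sum $E_vf=\sum_{u\preceq v}\Delta_uf$, the terms with $|u|$ even are
thus pairwise orthogonal in $L^2(w_v)$, and so are those with $|u|$ odd. Using
Lemma~\ref{integrate} again,
\[
 \int w_v|E_vf|^2\le2\sum_{u\preceq v}\int w_v|\Delta_uf|^2
 =2\sum_{u\preceq v}2^{|u|-|v|}\int w_u|\Delta_uf|^2 .
\]
Sum over $|v|=k$. Each $u$ with $|u|\le k$ occurs exactly $2^{k-|u|}$ times, so
Lemma~\ref{square} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
\emph{The Hankel norm.} The spectrum of $F_v$ lies in
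$(D\alpha_v,A_v)\times(D\beta_v,B_v)\subset\Lambda_v$. For analytic polynomials
$f$ and $g$, the product $fg$ has the same Fourier coefficients on $\Lambda_v$
as $E_vf\,E_vg$. The $x$-frequencies of $E_{v^-}f\,E_{v^-}g$ are below
$2A_{v^-}\le D\alpha_v$, so this function is orthogonal to $F_v$. Therefore
\[
 \int\overline{F_v}fg
 =\int\overline{F_v}\,\big(E_vf\,E_vg-E_{v^-}f\,E_{v^-}g\big)
 =\int\overline{F_v}\,\big(\Delta_vf\,E_vg+E_{v^-}f\,\Delta_vg\big).
\]
By Lemmas~\ref{integrate} and \ref{embed},
\[
 \sum_{v\ne o}\int w_v|E_vg|^2\le200N\|g\|_2^2,\qquad
 \sum_{v\ne o}\int w_v|E_{v^-}f|^2
 =\sum_{|u|<N}\int w_u|E_uf|^2\le200N\|f\|_2^2 .
\]
Since $|F_v|=w_v$, the Cauchy--Schwarz inequality and Lemma~\ref{square} give
$\|F\|_{\Hk}\le2\cdot10\sqrt{200N}\le300\sqrt N$ for every choice of signs in
\eqref{defF}.

\emph{The $L^4$ norm.} Take independent uniform signs. Then
\[
 \E\|F\|_4^4\ge\int\big(\E|F|^2\big)^2=\sum_{u,v\ne o}\int w_u^2w_v^2 .
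\]
For integers $0\le m_r\le4$ we have
$\int\prod_r\phi_r^{m_r}=\prod_r\int\phi^{m_r}$. Indeed, if $r$ has the largest
value of $\sigma$ among the factors, the product of the others has $x$-degree
at most $4D\sum_{j<\sigma(r)}(10D)^j<\alpha_r$. So $\phi_r^{m_r}$ may be
replaced by its mean, and we continue by induction.

Let $0\le k<i,j\le N$. There are $2^{i+j-k-1}$ ordered pairs $(u,v)$ with
$|u|=i$ and $|v|=j$ whose longest common prefix has length $k$. For such a
pair, $w_u^2w_v^2$ is a product of $i+j-k\le2N$ factors $\phi_r^2$ or
$\phi_r^4$ with distinct $r$. Hence
\[
 \int w_u^2w_v^2\ge2^{-(i+j-k)}\Big(1-\frac1{2N}\Big)^{2N}
 \ge\frac14\,2^{-(i+j-k)} .
\]
Each triple $(i,j,k)$ thus contributes at least $1/8$, and
$\E\|F\|_4^4\ge\frac18\sum_{k<N}(N-k)^2\ge N^3/24$. Some choice of signs does
at least as well as the average.
\end{proof}

\section{Lower bounds in real variables}\label{lower}

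We return to $\R^{\vec d}$ and the partition $\mathcal I=(I_1,\dots,I_l)$. The
following theorem settles every case of \eqref{claim}.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $1\le n_s\le|I_s|$.
\begin{enumerate}
\item For all $b\in L^1_{\rm loc}$,
\[
 \Gamma_{\vec1,p}(b)\le\Gamma_{\vec n,p}(b)\lesssim\Gamma_{\vec1,p}(b)
 \lesssim\|b\|_{\BI}.
\]
\item If $l=1$, then $\Gamma_{\vec n,p}(b)\sim\|b\|_{\BI}$.
\item If $l\ge2$, there are trigonometric polynomials $b_N$ with
$\Gamma_{\vec n,p}(b_N)/\|b_N\|_{\BI}\to0$. There is also a function
$b\in L^2_{\rm loc}$ with $\Gamma_{\vec n,2}(b)<\infty$ and $b\notin\BI$.
\end{enumerate}
\end{theorem}

A larger testing class does detect $\BI$. Let $\mathcal W_k$ be the countable
set of operators on $L^2(\R^{d_k})$ that change the signs of finitely many
wavelet coefficients. It contains the identity, and its members are
Calder\'on--Zygmund operators with uniform constants \cite{Me}.

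\begin{theorem}\label{repair}
For every $l\ge1$ and every bounded $b$,
\[
 \|b\|_{\BI}\sim\sup\|C(T_1,\dots,T_l;b)\|_{2\to2},
\]
where $T_s$ runs over the products $\bigotimes_{k\in I_s}W_k$ with
$W_k\in\mathcal W_k$.
\end{theorem}

The upper estimates in both theorems are proved in Section~\ref{upper}, and the
case $p\ne2$ of Theorem~\ref{main}(3) in Section~\ref{lp}. We begin with the
modulation argument.

\begin{lemma}\label{modulate}
$\Gamma_{\vec1,p}(b)\le\Gamma_{\vec n,p}(b)$.
\end{lemma}

\begin{proof}
Fix Riesz transforms $R_{k_s,j_s}$ with $k_s\in I_s$. Let $T_s$ be the product
of $R_{k_s,j_s}$ with $n_s-1$ transforms $R_{k,1}$ in other variables of $I_s$.
Let $M_\lambda$ be multiplication by $\exp(i\lambda\sum_kx_{k,1})$, where the
sum is over $k\notin\{k_1,\dots,k_l\}$. This is an isometry of $L^p$ and of
$L^{p'}$, and it commutes with $b$ and with each $R_{k_s,j_s}$.

For $k\notin\{k_1,\dots,k_l\}$, the symbol of $M_\lambda^{-1}R_{k,1}M_\lambda$
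is $-i(\xi_{k,1}+\lambda)/|\xi_k+\lambda e_1|$. It is bounded by $1$ and tends
to $-i$ as $\lambda\to+\infty$. For $f,g\in C_c^\infty$, dominated convergence
on the Fourier side shows that $M_\lambda^{-1}T_SM_\lambda f$ and
$M_\lambda^{-1}T_{S^c}^*M_\lambda g$ converge uniformly. The integrands in
\eqref{form} are supported in a fixed compact set, so
\[
 \langle C(T_1,\dots,T_l;b)M_\lambda f,M_\lambda g\rangle\longrightarrow
 (-i)^{\sum_s(n_s-1)}\langle C(R_{k_1,j_1},\dots,R_{k_l,j_l};b)f,g\rangle .
\]
The left side has modulus at most $\Gamma_{\vec n,p}(b)\|f\|_p\|g\|_{p'}$.
\end{proof}

Next we transplant the example. Suppose $l\ge2$. Fix $k_s\in I_s$, and let
$\theta_s=x_{k_s,1}$ be the first coordinate of $x_{k_s}$. For a function $F$
on $\T^2=(\R/2\pi\Z)^2$, put
\[
 b_F(x)=F(\theta_1,\theta_2)\prod_{s=3}^le^{i\theta_s}.
\]

\begin{lemma}\label{transfer}
If $F$ is a trigonometric polynomial with spectrum in $\{1,2,\dots\}^2$, then
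\[
 \Gamma_{\vec1,2}(b_F)\le2^l\|F\|_{\Hk},\qquad
 \|b_F\|_{\BI}\gtrsim\|F\|_4 .
\]
\end{lemma}

\begin{proof}
Only commutators with Riesz transforms in the variables $x_{k_1},\dots,x_{k_l}$
can be nonzero, so we discard the other variables. Such a commutator is the
tensor product of
\[
 K=[R_{k_1,j_1},[R_{k_2,j_2},F(\theta_1,\theta_2)]]
\]
with the operators $[R_{k_s,j_s},e^{i\theta_s}]$, $s\ge3$, each of norm at most
$2$.

Multiplication by $F(\theta_1,\theta_2)$ moves frequencies only by elements of
$\Z e_1\times\Z e_1$. On the Fourier side, $K$ therefore acts separately on
each coset of this group. Identify $\ell^2$ of a coset with $L^2(\T^2)$. Then
$K$ becomes $[\mu_1,[\mu_2,F]]$, where $\mu_1$ and $\mu_2$ are Fourier
multipliers in $x$ and in $y$ whose symbols have the form
\[
 \mu(a)=-i\,\frac{(\xi+ae_1)_j}{|\xi+ae_1|},\qquad a\in\Z .
\]
If $j=1$, the sequence $i\mu$ is monotone with values in $[-1,1]$. If $j>1$, it
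has constant sign, and its modulus is unimodal and at most $1$. In both cases
$\mu$ has total variation at most $2$. Thus $\mu_1$ is a scalar plus
$\sum_ac_aP^x_a$ with $\sum|c_a|\le2$, and similarly for $\mu_2$. By
\eqref{hankcomm}, $\|K\|\le4\|F\|_{\Hk}$. This proves the first inequality.

For the second, let $G$ be the projection of $|F|^2F$ onto the frequencies
$\{1,2,\dots\}^2$. By M.~Riesz's theorem in each variable,
\begin{equation}\label{G}
 \int_{\T^2}F\overline G=\|F\|_4^4,\qquad
 \|G\|_1\le\|G\|_{4/3}\lesssim\|F\|_4^3 .
\end{equation}
Take $\Phi$ with $\widehat\Phi\in C_c^\infty$ and $\int\Phi=1$. Let
$\Phi_\delta(x)=\delta^{m}\Phi(\delta x)$, where $m=\sum_sd_{k_s}$, and put
$h_\delta=b_G\Phi_\delta$. For small $\delta$ we have
$\int b_F\overline{h_\delta}=\|F\|_4^4$. By periodicity,
$\|h_\delta\|_1\to\|G\|_1\|\Phi\|_1$ as $\delta\to0$.

Let $R$ be one of the products of Riesz transforms in the definition of the
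$H^1$ norm, and let $\rho$ be its symbol. The finitely many frequencies
$\omega$ of $b_G$ have the form $(a_1e_1,\dots,a_le_1)$ with all $a_s\ge1$. So
$\rho$ is smooth near each of them and takes the same value $c$ at all of them,
with $|c|\le1$. Since $(\rho(\omega+\delta\,\cdot)-c)\widehat\Phi\to0$ in
$C_c^\infty$, we get $\|(R-c)(e^{i\omega\cdot x}\Phi_\delta)\|_1\to0$. Hence
$\|Rh_\delta-ch_\delta\|_1\to0$, and
$\limsup_{\delta\to0}\|h_\delta\|_{H^1}\lesssim\|G\|_1$. Duality and \eqref{G}
now give $\|F\|_4^4\lesssim\|b_F\|_{\BMO}\|F\|_4^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) consists of Lemma~\ref{modulate} and Lemma~\ref{leibniz} below. For
$l=1$, Lemma~\ref{slice} and (A) give $\Gamma_{\vec1,p}(b)\sim\|b\|_{\BI}$, so
(2) follows from (1).

For (3), let $b_N=b_F$ with $F$ from Theorem~\ref{example}. By (1) and
Lemma~\ref{transfer},
\begin{equation}\label{ratio}
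 \Gamma_{\vec n,2}(b_N)\lesssim N^{1/2},\qquad
 \|b_N\|_{\BI}\gtrsim N^{3/4}.
\end{equation}
This proves the first assertion for $p=2$.

To obtain a single symbol, consider the functions $F\in L^2(\T^2)$ with
spectrum in $\{1,2,\dots\}^2$ and $\|F\|_{\Hk}<\infty$. They form a Banach
space, because $\|F\|_2\le\|F\|_{\Hk}$. By Theorem~\ref{example} and the closed
graph theorem, this space contains some $F\notin L^4$. Its Fej\'er means
$F^{[m]}$ are averages of translates of $F$, so
$\|F^{[m]}\|_{\Hk}\le\|F\|_{\Hk}$. Also $b_{F^{[m]}}\to b_F$ in
$L^1_{\rm loc}$. Lemma~\ref{transfer}, \eqref{form} and (1) give
$\Gamma_{\vec n,2}(b_F)<\infty$.

If $b_F$ were in $\BI$, then the functions $b_{F^{[m]}}$, as averages of its
translates, would be bounded in $\BI$. Lemma~\ref{transfer} would give
$\sup_m\|F^{[m]}\|_4<\infty$, and hence $F\in L^4$, a contradiction.
\end{proof}

\begin{proof}[Proof of the lower estimate in Theorem~\ref{repair}]
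We may take all but one of the $W_k$ in each block to be the identity. By
Lemma~\ref{slice}, it is then enough to treat the case where each block is a
single variable.

Let $\Psi$ be a finite set of product wavelets with $Q_\psi\subset U$, and let
$f$ be the indicator of the union of their supports. The strong maximal theorem
gives $\|f\|_2^2\lesssim|U|$. In each variable, assign independent uniform
signs to the wavelets that occur as factors of members of $\Psi$, and the sign
$+1$ to all others. This defines random operators $W_s\in\mathcal W_s$. Put
$C=C(W_1,\dots,W_l;b)$.

Let $\psi=\psi_1\otimes\dots\otimes\psi_l\in\Psi$, and let $\varepsilon_s$ be
the sign assigned to $\psi_s$. Then $W_s^*\psi=\varepsilon_s\psi$. Moreover,
$\pi_s=\E[\varepsilon_sW_s]$ is the orthogonal projection onto $\psi_s$ in the
$s$th variable. By \eqref{form},
\[
 \E\big[\varepsilon_1\cdots\varepsilon_l\langle Cf,\psi\rangle\big]
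 =\sum_S(-1)^{|S|}\langle b\,\pi_Sf,\psi\rangle=\langle b,\psi\rangle .
\]
For the last equality, note that $f=1$ on the product set
$\operatorname{supp}\psi$ and that each $\psi_s$ has mean zero. So $\pi_Sf$
vanishes on $\operatorname{supp}\psi$ whenever $S\ne\emptyset$. The
inequalities of Jensen and Bessel now give
\[
 \sum_{\psi\in\Psi}|\langle b,\psi\rangle|^2\le\E\|Cf\|_2^2
 \lesssim|U|\sup\|C\|_{2\to2}^2 ,
\]
and \eqref{carleson} completes the proof.
\end{proof}

\section{Upper bounds in real variables}\label{upper}

For tensor products, the upper estimates follow from the Leibniz rule, as
observed in \cite{OPS}.

\begin{lemma}\label{leibniz}
$\Gamma_{\vec n,p}(b)\lesssim\Gamma_{\vec1,p}(b)\lesssim\|b\|_{\BI}$.
\end{lemma}

\begin{proof}
Apply the identity
\[
 [U_1\cdots U_m,X]=\sum_{i=1}^mU_1\cdots U_{i-1}[U_i,X]U_{i+1}\cdots U_m
\]
in every block. It writes $\langle C(T_1,\dots,T_l;b)f,g\rangle$ as a sum of
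$n_1\cdots n_l$ terms
\[
 \langle C(R_{k_1,j_1},\dots,R_{k_l,j_l};b)Bf,A^*g\rangle .
\]
Here $A$ and $B$ are products of Riesz transforms that act in disjoint sets of
the remaining variables $x'$. The commutator is local in $x'$, and in each of
these variables one of $Bf$ and $A^*g$ has compact support. So we may multiply
both functions by a smooth cutoff in $x'$, with values in $[0,1]$, that makes
them test functions and leaves the term unchanged. Each term is therefore
$\lesssim\Gamma_{\vec1,p}(b)\|f\|_p\|g\|_{p'}$.

The second inequality follows from Lemma~\ref{slice} and (B).
\end{proof}

For bounded $b$ the same expansion applies to products of the unitary operators
$W_k$, with no need for cutoffs. Using (C) in place of (B), we obtain the upper
estimate in Theorem~\ref{repair}.

\section{Failure of weak factorization}

Let $H^q(\mathbb D^2)$ be the analytic subspace of $L^q(\T^2)$. The weak
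product $H^2\odot H^2$ consists of the sums $h=\sum_if_ig_i$ with
$f_i,g_i\in H^2(\mathbb D^2)$ and $\sum_i\|f_i\|_2\|g_i\|_2<\infty$. Its norm
$\|h\|_\odot$ is the infimum of the last sum over all representations of $h$.

\begin{theorem}
The space $H^2\odot H^2$ does not contain $H^{4/3}(\mathbb D^2)$. In
particular, it is a proper subspace of $H^1(\mathbb D^2)$.
\end{theorem}

\begin{proof}
Otherwise the closed graph theorem gives $\|h\|_\odot\lesssim\|h\|_{4/3}$ on
$H^{4/3}(\mathbb D^2)$. Take $F$ from Theorem~\ref{example} and $G$ from
\eqref{G}. Then
\[
 \|F\|_4^4=\int\overline FG\le\|F\|_{\Hk}\|G\|_\odot
 \lesssim\|F\|_{\Hk}\|F\|_4^3 ,
\]
which is impossible for large $N$.
\end{proof}

The factorization of the predual of $\BMO_{(13)(2)}$ stated in
\cite[Section 6]{OPS} fails as well. Pairing it with $b_N$ would give
$\|b_N\|_{\BI}\lesssim\Gamma_{(2,1),2}(b_N)$, contrary to \eqref{ratio}.

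\section{The counterexample in $L^p$}\label{lp}

It remains to prove Theorem~\ref{main}(3) for $p\ne2$. Choose $1<q<\infty$ and
$0<\vartheta<1$ with $1/p=\vartheta/2+(1-\vartheta)/q$. The symbols $b_N$ are
bounded, so their $\BI$ norms are finite. The Riesz--Thorin theorem,
Theorem~\ref{main}(1) for the exponent $q$, and \eqref{ratio} give
\[
 \frac{\Gamma_{\vec n,p}(b_N)}{\|b_N\|_{\BI}}
 \le\Big(\frac{\Gamma_{\vec n,2}(b_N)}{\|b_N\|_{\BI}}\Big)^{\vartheta}
 \Big(\frac{\Gamma_{\vec n,q}(b_N)}{\|b_N\|_{\BI}}\Big)^{1-\vartheta}
 \lesssim N^{-\vartheta/4}\longrightarrow0 .
\]
This completes the proof of Theorem~\ref{main}.

\end{document}
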